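\documentclass[prb,onecolumn]{revtex4}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem*{corollary}{Corollary}
\newcommand{\beq}{\begin{equation}}
\newcommand{\eeq}{\end{equation}}
\newcommand{\ee}{\mathbf e}
\newcommand{\eps}{\varepsilon}
\newcommand{\cL}{\mathcal L}
\begin{document}

\begin{abstract}
We analyze the model behind the KTHNY theory of melting: a harmonic two-dimensional crystal with dislocations and disclinations, at zero mean stress. For arbitrary positive core energies we prove that, in the thermodynamic limit, either both elastic moduli vanish or the reduced Young's modulus is at least $16\pi$. The constant is optimal. The temperature at which the modulus of a finite clamped sample crosses $16\pi$ is an upper bound on the melting temperature and converges to it, whatever the order of the transition. For large core energies we prove that melting takes two steps: in an intermediate temperature range the moduli vanish while orientational correlations decay no faster than a power of distance. No external pressure is needed for this. The results concern the defect model, not Lennard-Jones particles.
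\end{abstract}

\title{The Bound $16\pi$ and Two-Step Melting in the Defect Model\\ of a Two-Dimensional Crystal at Zero Stress}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

In the theory of Kosterlitz, Thouless, Halperin, Nelson and Young (KTHNY)~\cite{kt,nh,y}, a two-dimensional crystal melts in two steps. Dislocations unbind first, and the reduced Young's modulus $K$ falls from $16\pi$ to zero. The resulting hexatic fluid keeps algebraic orientational order until disclinations unbind. These predictions rest on recursion relations truncated at low order in the defect fugacities.

Experiments on colloids support the value $16\pi$~\cite{colloid}. Simulations give a more varied picture. Asenjo et al.~\cite{asenjo} studied Lennard-Jones particles at zero pressure. They found $K$ compatible with $16\pi$ near melting but no stable hexatic, and attributed its absence to limited system size. Larger simulations have since found hexatic phases of hard and soft disks~\cite{krauth}, and direct first-order melting of the Lennard-Jones solid at low temperature~\cite{li}. In lattice models of the defects themselves, the scenario depends on short-distance parameters such as the core energy~\cite{saito,jk}. One would therefore like to know which KTHNY predictions are exact.

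Mathematical work has mostly concerned scalar charges. Fr\"ohlich and Spencer~\cite{fs} established the dipole phase of the Coulomb gas, and Marchetti and Klein~\cite{mk} reached its sharp threshold at small fugacity. Chayes~\cite{chayes} and Lammers~\cite{lammers} proved a jump in stiffness, without the sharp constant. The closest result to ours is a recent preprint~\cite{oai} on discrete Gaussian height models. It proves that their effective temperature is either zero or at least the universal value, and that this value is attained at the transition. It uses the inequalities of Regev and Stephens-Davidowitz~\cite{rsd}, earlier applied to heights in Ref.~\onlinecite{ahps}, together with the convergence of the response of large boxes. We use both ingredients too.

The elastic problem does not reduce to the scalar one. Its charges are vectors with angle-dependent interactions, two moduli are renormalized, and grain boundaries have no long-range energy. Low-temperature order in the presence of dislocations has been proved in three dimensions~\cite{bchmr,gt}. Giuliani and Theil~\cite{gt} raised the question of orientational order in two dimensions, for an atomistic model, and suggested adapting Ref.~\onlinecite{fs}. Localization and delocalization of the integer-valued membrane, which is dual to a pure disclination gas~\cite{nelson}, are studied in Ref.~\onlinecite{cdh}. We have not compared that work with ours in detail, and claim no priority for the mere existence of low- and high-temperature regimes.

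This paper treats the elastic model with both kinds of defect. The main result, Theorem~\ref{t1}, is that the macroscopic Young's modulus never lies strictly between $0$ and $16\pi$. It needs no small parameter. Theorem~\ref{t2} shows that the constant is optimal. Theorems~\ref{t3} and~\ref{t4} show that rigidity and orientational order can be lost at different temperatures.

\section{Elastic Defect Model}

\subsection{States and observables}

Lengths are in units of the lattice constant and energies in units of $k_BT$. An elasticity tensor $C$ is a quadratic form $C[\ee]=\ee:C\ee$ on symmetric matrices. If it is isotropic, its bulk, shear and Young's moduli are given by
\[
C[\ee]=B(\mathrm{tr}\,\ee)^2+2\mu\,|\ee-\tfrac12(\mathrm{tr}\,\ee)I|^2,\qquad K=\frac{4B\mu}{B+\mu},
\]
with $K=0$ if $C=0$. The bare tensor $C_0$ is isotropic, with $B_0,\mu_0>0$. Write $v^\perp=(v_2,-v_1)$. For a vector field $v$, let $\sigma(v)$ be the matrix with rows $\nabla^\perp v_i$. Then $\sigma[a]=\sigma(\nabla^\perp a)$ is the stress with Airy function $a$.

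Let $\mathcal B$ be the unit triangular lattice. Defects sit on the sites of the mesh $\mathcal T=(3/\pi)\mathcal B^\perp$, whose hexagonal cells have area $A$. With this choice, opposite elementary disclinations on neighboring sites form an elementary dislocation. Cores are smeared with a smooth radial probability density $\rho$ supported in a disk of radius $1/10$, and we write $\bar f=\rho*f$.

A \emph{state} $\gamma=(\eps,b,s)$ consists of a square-integrable symmetric strain $\eps$, Burgers vectors $b_t\in\mathcal B$ and disclination charges $s_t\in(\pi/3)\mathbb Z$, all of bounded support. They obey the usual incompatibility condition: for all smooth $a$,
\beq\label{inc}
\int\eps:\sigma[a]=\sum_{t\in\mathcal T}\big[b_t\cdot\nabla^\perp\bar a(t)+s_t\bar a(t)\big].
\eeq
The energy is $\frac12\|\gamma\|^2$, where
\[
\|\gamma\|^2=\int C_0[\eps]+2E_c\sum_t|b_t|^2+2E_s\sum_t s_t^2,\qquad E_c,E_s>0 .
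\]
This is the defect energy of Ref.~\onlinecite{nh} with a definite cutoff. The bare Frank constant is $K_A=2E_cA$. All real triples of finite norm, without the constraint (\ref{inc}), form a Hilbert space $H$ with scalar product $(\cdot,\cdot)$.

Taking $a$ affine in (\ref{inc}) shows that the total charges
\[
S=\sum_ts_t,\qquad P=\sum_t(b_t+s_tt^\perp)\in\mathcal B
\]
vanish. Conversely, any neutral set of cores in a connected Lipschitz domain is carried by a strain supported there, by the Poincar\'e inequality and the Riesz theorem.

A \emph{sample} $\Omega$ is a finite union of cells. The states vanishing outside $\Omega$ form a group $\Gamma_\Omega$, which describes a clamped boundary. Its defect-free elements, the phonons, form a subspace $V$. In the Gibbs average $\langle\cdot\rangle$, a class $\gamma\in\Gamma_\Omega/V$ has weight $e^{-\mathrm{dist}(\gamma,V)^2/2}$, and the component along $V$ is an independent standard Gaussian. The mean stress vanishes by the symmetry $\gamma\to-\gamma$.

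For $\Gamma=\Gamma_\Omega$, or a direct sum of such groups, the free energy cost of imposing $w\in H$ is
\[
F_\Gamma(w)=-\log\frac{Z(w)}{Z(0)},\qquad Z(w)=\sum_{\gamma\in\Gamma/V}e^{-\mathrm{dist}(w+\gamma,V)^2/2}.
\]
Let $q_\Gamma(u)=\partial_u^2F_\Gamma(0)$. We abbreviate $F_\Omega(w)=F_{\Gamma_\Omega}(w1_\Omega)$, and likewise $q_\Omega$. A strain $\eps$ is identified with $(\eps,0,0)$.

Let $R=[-1,1)t_1+[-1,1)t_2$, where $t_1,t_2$ are shortest vectors generating $\mathcal T$. For a polygon $D$, the sample $nD$ consists of the cells whose centers lie in the $n$-fold dilate of $D$. The isothermal elasticity tensor of $nR$ is
\[
C_n[\ee]=q_{nR}(\ee)/|nR| ,
\]
the second derivative of its free energy density with respect to an imposed strain.

Away from the cores, the bond angle obeys $\nabla\theta=\mathrm{curl}\,\eps$. Join two cell corners $y$ and $x$ by a simple path along cell sides. Let $v$ be the unit current along the path, convolved with $\rho$; it vanishes on the cores. We set
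\[
\theta_x-\theta_y=\int\eps:\sigma(v),\qquad g_6(x,y)=\langle\cos6(\theta_x-\theta_y)\rangle ,
\]
with the average taken in $nR$. By (\ref{inc}), changing the path changes $\theta_x-\theta_y$ by a multiple of $\pi/3$.

\subsection{Gaussian inequalities}

Parts (i) and (iii) of the next lemma come from Ref.~\onlinecite{rsd}, and the consequence (ii) appears in Ref.~\onlinecite{oai}. We include the short proof.

\begin{lemma}\label{l1}
Let $Q\ge0$ be a quadratic form on a finite-dimensional space, positive definite on the span of a lattice $\cL$. Put $\Theta(w)=\sum_{k\in\cL}e^{-Q(k+w)/2}$, $F=-\log[\Theta/\Theta(0)]$ and $q(u)=\partial_u^2F(0)$. Then:

(i) $F$ is even, $0\le F\le q/2$, and $\partial_u^2F(w)\le q(u)\le Q(u)$.

(ii) $\sqrt{2F(w+u)}\le\sqrt{2F(w)}+\sqrt{Q(u)}$.

(iii) $F$ does not decrease if $Q$ is increased or $\cL$ is replaced by a sublattice.
\end{lemma}

\begin{proof}
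Poisson summation gives $F\ge0$. For a class $\iota\in\cL/2\cL$, let $\Theta_\iota(w)=\sum_{k\in\iota}e^{-Q(k+w)/4}$. Passing to the sum and difference of the summation variables gives $\Theta(w)\Theta(u)=\sum_\iota\Theta_\iota(w+u)\Theta_\iota(w-u)$. The Cauchy--Schwarz inequality and the case $u=0$ of this identity yield
\beq\label{par}
F(w+u)+F(w-u)\le2F(w)+2F(u).
\eeq
Letting $u\to0$ gives $\partial_u^2F(w)\le q(u)$, and hence $F\le q/2$. Also $\partial_u^2F(w)=Q(u)-\mathrm{Var}_w\,Q(k,u)$. Thus $q\le Q$, and the covariance of $k$ is smallest at $w=0$.

The function $\phi(t)=F(w+tu)$ has $\phi\ge0$ and $\phi''\le Q(u)$, so $\phi'(0)^2\le2\phi(0)Q(u)$. Taylor's formula gives (ii).

The derivative of $F(w)$ along an increment $Q'\ge0$ of $Q$ is $\frac12[\langle Q'(k+w)\rangle_w-\langle Q'(k)\rangle_0]$. This is nonnegative by the covariance bound. Finally, let $f=e^{-F}$ for a sublattice $\cL'$. By (\ref{par}), $2f(w)f(k)\le f(w+k)+f(w-k)$. Summing over $k\in\cL/\cL'$ completes (iii).
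\end{proof}

We use three consequences. First, disjoint samples have orthogonal groups, so
\beq\label{sub}
F_{\Omega\cup\Omega'}\le F_\Omega+F_{\Omega'},\qquad q_{\Omega\cup\Omega'}\le q_\Omega+q_{\Omega'} .
\eeq

Second, let $\Gamma_0\subset\Gamma$ have free energy $F_0$ and Hessian $q_0$. Let $\tau_1,\dots,\tau_J\in\Gamma$ have defect parts that are linearly independent modulo the span of those of $\Gamma_0$. Then
\beq\label{star}
e^{-F_\Gamma(w)}\ge
\frac{\sum_{k\in\mathbb Z^J}e^{-|k|^2-F_0(w+k\cdot\tau)}}{\sum_{k\in\mathbb Z^J}e^{-|k|^2-F_0(k\cdot\tau)}} .
\eeq
Indeed, the right side is $\Theta(w)/\Theta(0)$ for the lattice generated by $\Gamma_0$ and the $\tau_j$, with $2|k|^2$ added to $Q$. Dropping that term and admitting all phonons of $\Gamma$ lowers $Q$. Admitting all defects of $\Gamma$ enlarges the lattice. So (iii) applies.

Third, let $\cL^*=\{\xi\in\mathrm{span}\,\Gamma:(\xi,\Gamma)\subset2\pi\mathbb Z\}$, a lattice orthogonal to $V$. For $w\in\mathrm{span}\,\Gamma$, Poisson summation gives
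\beq\label{dual}
e^{-\Psi(w)}\equiv\langle\cos(\gamma,w)\rangle=\frac{\sum_{\xi\in w+\cL^*}e^{-\|\xi\|^2/2}}{\sum_{\xi\in\cL^*}e^{-\|\xi\|^2/2}} .
\eeq
Hence Lemma~\ref{l1} also applies to $\Psi$.

\section{Results}

Below, $c$ denotes a positive constant that may change from line to line.

\subsection{Young's modulus is either zero or at least $16\pi$}

\begin{theorem}\label{t1}
For all $B_0,\mu_0,E_c,E_s>0$, the tensors $C_n$ converge to an isotropic tensor $C_R$, and $0\le C_R\le C_n\le C_0$ for every $n$. Either $C_R=0$ or
\[
K_R\ge16\pi .
\]
\end{theorem}

The proof has three steps. The first constructs $C_R$. The second shows that, if $C_R\ne0$, forcing a dislocation into a sample costs a free energy that diverges with the sample size. This divergence controls the overcounting in the energy--entropy argument of Ref.~\onlinecite{kt}, which is the third step.

\medskip\noindent\emph{Step 1: the thermodynamic limit.}
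Let $\eps$ be continuous near the closure of a polygon $D$, and put $\eps_n=n^{-1}\eps(\cdot/n)$. Fill $nD$ with disjoint translates of $\ell R$, leaving an area $O(n\ell)$. On each translate, $\eps_n$ is within $o(1/n)$ of a constant. By (\ref{sub}) and $0\le q\le\|\cdot\|^2$,
\[
\limsup_nq_{nD}(\eps_n)\le\int_DC_\ell[\eps].
\]
For $D=R$ and constant $\eps$, this says $\limsup_nC_n[\ee]\le C_\ell[\ee]$ for every $\ell$. So $C_n$ converges to a limit $C_R\le C_\ell$. Letting $\ell\to\infty$ gives
\beq\label{hom}
\limsup_n\,2F_{nD}(\eps_n)\le\limsup_nq_{nD}(\eps_n)\le\int_DC_R[\eps].
\eeq
Taking for $D$ the rhombus $R$ rotated by $60^\circ$ shows that $C_R$ dominates its own rotation. Six such rotations force equality. An elasticity tensor with sixfold symmetry is isotropic.

\medskip
Assume from now on that $C_R\ne0$, and put $\nu=(B_R-\mu_R)/(B_R+\mu_R)\in[-1,1]$. Choose axes so that $b_*=(1,0)\in\mathcal B$. In polar coordinates $(r,\varphi)$, let $\beta_*$ be the gradient of the multivalued Volterra displacement
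\[
\frac1{2\pi}\Big(\varphi+\frac{1+\nu}4\sin2\varphi,\ -\frac{1-\nu}2\log r-\frac{1+\nu}4\cos2\varphi\Big).
\]
It is homogeneous of degree $-1$, and its curl is $b_*$ times a delta function. Direct calculation gives
\[
C_R[\mathrm{sym}\,\beta_*]=\frac{B_R(1-\nu)^2\sin^2\varphi+\mu_R(1+\nu)^2\cos^2\varphi}{4\pi^2r^2},
\]
and therefore
\beq\label{volt}
\frac12\int_{1<r<M}C_R[\mathrm{sym}\,\beta_*]=\frac{K_R}{8\pi}\log M .
\eeq
This holds even if one of the two moduli vanishes.

Modify $\beta_*$ inside the core so that it is smooth with curl $b_*\rho$. Its symmetric part, together with the Burgers vector $b_*$ at the origin, defines a triple $w_*$. Put
\[
\phi_n(m)=F_{nR}(mw_*)\ge0 .
\]
More generally, let $\beta$ be smooth and curl-free except at finitely many points of $\mathcal T$, near each of which it is an integer multiple of a translate of $\beta_*$. We write $w_n[\beta]$ for the triple obtained from $n^{-1}\beta(\cdot/n)$ by the same modification at each core.

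\medskip\noindent\emph{Step 2: $\phi_n(m)\to\infty$ for every integer $m\ne0$.}
Suppose that $\phi_n(m)$ stays bounded along a subsequence. Take $y=2t_1$ or $y=2t_2$, and let $D$ be $4R$ with the two blocks $\pm y+R$ removed. Choose $\beta$ with compact support inside $4R$, equal to $\pm m\beta_*(\cdot\mp y)$ near the closed blocks, and smooth and curl-free elsewhere. To obtain it, start from $m[\beta_*(\cdot-y)-\beta_*(\cdot+y)]$. The unwanted term near each block is a gradient, and so is the whole field outside $3R$. Subtract the gradients of cut-off versions of these potentials.

The integrals of $\beta$ over the two blocks cancel. Integrating $\mathrm{curl}\,\beta$ against linear functions then gives
\beq\label{mom}
\int_D\beta=2m\,b_*\otimes y^\perp .
\eeq

For large $n$, $\tau=w_n[\beta]$ belongs to $\Gamma=\Gamma_{4nR}$. Fill $nD$ with translates of $\ell R$ as in Step 1. Let $\Gamma_0$ be the direct sum of the groups of these tiles and of the two blocks $n(\pm y+R)$. Let $u$ be the strain $\ee/n$ on $4nR$. Apply (\ref{star}) with $J=1$ and $w=tu$, and compare the terms of order $t^2$:
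\[
q_\Gamma(u)\le\sum_{k\in\mathbb Z}p_k\big[\partial_u^2F_0(k\tau)-(\partial_uF_0(k\tau))^2\big],
\qquad p_k\propto e^{-k^2-F_0(k\tau)},\quad\sum_kp_k=1 .
\]
Lemma~\ref{l1}(i) and $\sum_ke^{-k^2}<2$ give
\beq\label{gap}
q_0(u)-q_\Gamma(u)\ge e^{-1-F_0(\tau)}\,(\partial_uF_0(\tau))^2 .
\eeq

Let $n\to\infty$ along the subsequence, with $\ell$ fixed. The left side tends to $|D|(C_\ell-C_R)[\ee]$. Moreover $F_0(\tau)\le2\phi_n(m)+\frac12\|\tau1_{nD}\|^2\le c$, with $c$ independent of $\ell$.

In $\partial_uF_0(\tau)$, the two large blocks cancel exactly: they are translates of each other, they carry $\pm mw_*$, and $\partial_uF$ is odd. On each small tile, $F$ is a fixed smooth function, and $\tau$ and $u$ have norm $O(1/n)$. The tile therefore contributes the bilinear form $q_{\ell R}(\tau,u)$, up to $O(n^{-3})$. The uncovered area contributes $O(\ell/n)$. Summing and using (\ref{mom}),
\[
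\partial_uF_0(\tau)\to\int_D\beta:C_\ell\ee=2m\,b_*\cdot(C_\ell\ee)y^\perp .
\]

Now let $\ell\to\infty$ in (\ref{gap}). We get $b_*\cdot(C_R\ee)y^\perp=0$ for both choices of $y$, so $(C_R\ee)b_*=0$ for every $\ee$. But the matrix $C_R\ee$ is invertible for a dilation if $B_R>0$, and for a pure shear if $\mu_R>0$. This is a contradiction.

\medskip\noindent\emph{Step 3: energy against entropy.}
Fix an odd $M\ge5$. The sample $MnR$ is tiled by blocks $n(y+R)$ with $y\in2\mathcal T$. Let $\Gamma_0$ be the direct sum of their groups. Let $y_1,\dots,y_J$ be the nonzero points of $2\mathcal T$ in $(M/2)R$, so that $J\ge M^2/c$. In this step, $c$ does not depend on $M$ or $n$.

Outside $(2M/3)R$ we have $\beta_*-\beta_*(\cdot-y_j)=\nabla f_j$, where we may take $|f_j|\le c$ within $MR$. Let $\chi$ be smooth, equal to $0$ on $\frac34R$ and to $1$ outside $\frac78R$. Put
\[
\beta_j=\beta_*(\cdot-y_j)+\nabla\big[\chi(\cdot/M)f_j\big],\qquad\tau_j=w_n[\beta_j]-w_* .
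\]
For large $n$, $\tau_j\in\Gamma_{MnR}$. Adding $\tau_j$ to $w_*$ moves the dislocation to block $j$ without changing the boundary values. The $\tau_j$ are independent in the required sense, because elements of $\Gamma_0$ are neutral in every block.

We apply (\ref{star}) to $w_*$, restricted to $MnR$. In $F_0(w_*+\tau_j)$, block $j$ contributes exactly $\phi_n(1)$. On the other blocks we use (\ref{hom}) and (\ref{volt}), noting that $|\beta_j|\le c/M$ where $\chi\ne0$. Thus
\[
F_0(w_*+\tau_j)\le\phi_n(1)+\frac{K_R}{8\pi}\log M+c+o(1)\qquad(n\to\infty).
\]

The denominator of (\ref{star}) tends to $1$. To see this, fix $k\ne0$ and pick $j$ with $k_j\ne0$. On block $j$, $k\cdot\tau$ is a translate of $k_jw_*$ plus a vector whose norm is bounded in $n$. By Lemma~\ref{l1}(ii) and Step 2, $F_0(k\cdot\tau)\to\infty$. The factor $e^{-|k|^2}$ permits dominated convergence.

Keeping only the $J$ unit vectors $k$ in the numerator, we obtain
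\[
\phi_{Mn}(1)\le\phi_n(1)+\Big(\frac{K_R}{8\pi}-2\Big)\log M+c+o(1).
\]
If $K_R<16\pi$, we can fix $M$ so large that $\phi_{Mn}(1)\le\phi_n(1)-1$ for all large $n$. Iterating contradicts $\phi_n(1)\ge0$. This proves Theorem~\ref{t1}. \qed

\subsection{Costly defects bind into neutral clusters}

To prove that order exists, we adapt the multiscale expansion of Refs.~\onlinecite{fs,mk}. Its two basic operations, merging and screening, are due to Fr\"ohlich and Spencer. We treat two cases together, in $\Omega=nR$.

\emph{Case I.} The charges are $\eta=(b,s)$, the field is $u=\eps$, and $\eta(a)$ is the right side of (\ref{inc}). Affine functions are called \emph{null}, the total charge is $(S,P)$, and $\kappa=K_0/8\pi$.

\emph{Case II.} The $b_t$ take all real values and belong to the field $u=(\eps,b)$. The charges are $\eta=s$, with $\eta(a)=\sum_ts_t\bar a(t)$. Constants are null, the total charge is $S$, and $\kappa=\pi K_A/36$.

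In both cases (\ref{inc}) reads $(u,h_a)=\eta(a)$. Here $h_a$ is the restriction to $\Omega$ of $C_0^{-1}\sigma[a]$ in Case I, and of $(C_0^{-1}\sigma[a],-\nabla^\perp\bar a/2E_c)$ in Case II. The Poincar\'e inequality on each cell gives, for any $\delta>0$,
\beq\label{poin}
A\sum_t|\bar v(t)|^2\le(1+\delta)\int|v|^2+c_\delta\int|\nabla v|^2 .
\eeq
For compactly supported $a$ we have $\int\det\nabla^2a=0$. Hence
\beq\label{ha}
\text{I: }\ \|h_a\|^2\le\frac1{K_0}\int(\Delta a)^2,\qquad
\text{II: }\ \|h_a\|^2\le\frac{1+\delta}{K_A}\int|\nabla a|^2+c\int|\nabla^2a|^2 .
\eeq

For neutral $\eta$, let $u[\eta]$ be the compatible field of least norm, and let $E(\eta)$ be the core energy of the charges. For a real linear functional $\psi$, define
\[
G(\psi)=\sum_{\eta\ \rm neutral}e^{-E(\eta)-\|u[\eta]\|^2/2+i\psi(\eta)} .
\]
Extend $u[\cdot]$ linearly to all $\eta$. Let $\xi$ be a standard Gaussian field and $e^{i\vartheta(\eta)}$ a uniformly random character of the total charge. We write $\mathbb E$ for their joint average.

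A \emph{cluster} consists of charges $\eta$, a smooth function $a$, an activity $z>0$, and a bounded set $X$. The set contains the cores of $\eta$, the support of $a$, and at least one cell of $\Omega$. The phase of the cluster is
\[
\alpha=(\xi,u[\eta]-h_a)+\vartheta(\eta)+\psi(\eta).
\]

Assume $\kappa>2$, and fix $\delta\in(0,\frac12)$ with $\kappa(1-\delta)/(1+\delta)^3>2+2\delta$. For a large integer $L$, put
\[
L_k=2^kL,\qquad d_0=1,\qquad d_{k+1}=L_kd_k,\qquad r_k=2L_k^\delta d_k .
\]
Constants below do not depend on $L$, $k$, $n$, or the core energies in $E(\eta)$. The size of $\eta$ at scale $k$ is
\[
\text{I: }\ |\eta|_k=\sup\{|\eta(a)|:|a|\le d_k,\ |\nabla a|\le1\},\qquad\text{II: }\ |\eta|_k=\sum_t|s_t| .
\]
It is subadditive, and $|\eta|_{k+1}\le L_k|\eta|_k$.

\begin{lemma}\label{l2}
Let $L$ be large, and then let the core energies in $E(\eta)$ be large. For every $n$, $G(\psi)$ is a convex combination of terms $\mathbb E\prod_i(1+z_i\cos\alpha_i)$. The coefficients and clusters do not depend on $\psi$, and all clusters are neutral. With at most one exception per term, each cluster has a generation $j$ with $d_j\le2n$, lies in a disk of radius $r_j$, and satisfies
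\beq\label{frozen}
z(1+|\eta|_j)^2\le cL_j^{-78}.
\eeq
Clusters of generation $j$ are at least $d_{j+1}$ apart. The exceptional cluster satisfies $z(1+|\eta|_k)^2\le L^{-80}$ for some $k$ with $d_k\ge2n$.
\end{lemma}

\begin{proof}
Group the cells into nested rhombic $k$-\emph{boxes} of $d_k\times d_k$ cells. Two $k$-boxes are adjacent if their indices differ by at most one in each coordinate.

We use induction on $k$. At stage $k$, each term has \emph{frozen} clusters of generations $j<k$, with the stated properties, and \emph{live} clusters. The sets $X$ of the live clusters are disjoint connected unions of $k$-boxes. With $|X|$ the number of boxes, they satisfy
\beq\label{live}
z(1+|\eta|_k)^2e^{|X|}\le L_k^{-80}.
\eeq

\emph{Start.} With $a=0$, $G$ is the average of a product over cells of factors $1+\sum_{\eta\ne0}e^{-E(\eta)}\cos\alpha$. For large core energies, $\sum_{\eta\ne0}e^{1-E(\eta)}(1+|\eta|_0)^2\le L^{-80}$. Each factor is then a convex combination of $1$ and of factors $1+z\cos\alpha$ obeying (\ref{live}).

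\emph{Merging.} Let $p_i>0$ with $\sum p_i\le\frac12$. Expanding the cosines gives
\beq\label{merge}
\prod_i(1+z_i\cos\alpha_i)=W_0+\sum_{\varsigma\ne0}W_\varsigma\Big[1+\Big(\prod_{\varsigma_i\ne0}\frac{z_i}{p_i}\Big)\cos\sum_i\varsigma_i\alpha_i\Big],
\eeq
where $\varsigma_i\in\{0,\pm1\}$, $W_\varsigma=\prod_{\varsigma_i\ne0}(p_i/2)$ and $W_0=2-\prod(1+p_i)>0$. This is a convex combination. In each term, some clusters are deleted and the rest are fused into one, whose set is the union of theirs.

For a $(k+1)$-box $Y$, let $\hat Y$ be the $3\times3$ array of boxes centered on it, and let $X^+=\{Y:\hat Y\text{ overlaps }X\}$. Visit the boxes $Y$ one at a time. At each, apply (\ref{merge}) to all current live clusters that overlap $\hat Y$. There are at most $9L_k^2$ of them.

Call a cluster \emph{simple} if it consists of one stage-$k$ cluster with $|X|\le L_k^\delta$. Its $X^+$ lies in a $4\times4$ array. Each visit leaves at most one cluster, so at most $48$ of the simple clusters met at $Y$ have been through an earlier visit. Give these $p_i=1/200$, and all others $p_i=1/(36L_k^2)$.

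After the sweep, each $\hat Y$ overlaps at most one live cluster. The sets $X^+$ are therefore disjoint, and the clusters are at least $d_{k+1}$ apart. Each $X^+$ is connected, since clusters fused at $Y$ all have $Y$ in their $X^+$. Clusters that stay live receive $X^+$ as their new set.

\emph{Clusters that are not simple.} Consider one with stage-$k$ constituents $X_i$. Cutting a tour of a spanning tree of $X_i$ into pieces of $L_k$ boxes shows that $|X_i^+|\le16(1+2|X_i|/L_k)$. Each factor $1/p\le36L_k^2$ can be assigned to a distinct pair $(i,Y)$ with $Y\in X_i^+$. For large $L$, therefore,
\[
z(1+|\eta|_{k+1})^2e^{|X^+|}\le\prod_iL_k^{-78}e^{-|X_i|}(36eL_k^2)^{|X_i^+|}\le\prod_iL_k^{-45}e^{-|X_i|/2}.
\]
Either there are at least two constituents, or there is one with $|X_i|>L_k^\delta$. In both cases this is at most $L_{k+1}^{-80}$.

\emph{Simple clusters.} Their activity has grown by at most $36L_k^2\cdot200^{15}$, so they satisfy (\ref{frozen}) with $j=k$. The disk of radius $r_k$ around a point of $X$, called the center, contains the unit neighborhood of $X$. We freeze the neutral simple clusters. The charged ones must be screened.

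\emph{Screening.} Label a charged simple cluster $1$. Suppose that $a$ is null on the unit neighborhood of the set of every cluster in the term, and that $\eta_i(a)=0$ for $i\ne1$. Then the term is unchanged by
\beq\label{screen}
a_1\to a_1+a,\qquad z_1\to z_1e^{-\eta_1(a)+\|h_a\|^2/2}.
\eeq
To check this, expand the cosines in exponentials with signs $\varsigma_i\in\{0,\pm1\}$. Only neutral combinations survive the average over $\vartheta$. For these, $w=\sum\varsigma_i(u[\eta_i]-h_{a_i})$ satisfies $(w,h_a)=\varsigma_1\eta_1(a)$. The change in the Gaussian factor $e^{-\|w\|^2/2}$ thus cancels the change in $z_1$. Optimizing over multiples of $a$ multiplies $z_1$ by $\exp[-\eta_1(a)^2/2\|h_a\|^2]$, where any upper bound for $\|h_a\|$ may be used.

We first construct $a$ ignoring the older frozen clusters. Put the center of cluster $1$ at the origin, and let $\Lambda=\log(d_{k+1}/4r_k)=(1-\delta)\log L_k-\log8$. Take a smooth $f$ equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$, with $\int f'^2\le1+\delta$. Set $f_\Lambda(x)=f(\Lambda^{-1}\log(|x|/2r_k))$. Below, $o(1)$ refers to $L\to\infty$, uniformly in $k$.
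\begin{itemize}
\item In Case I with $S=0$, take $a=(\mathbf p\cdot x)f_\Lambda$, with a unit vector $\mathbf p$ such that $\eta_1(a)=|P|\ge1$. In polar coordinates, $\int(\Delta a)^2=4\pi\Lambda^{-1}\int f'^2+\pi\Lambda^{-3}\int f''^2$.
\item In Case II, take $a=\pm f_\Lambda$. Then $\eta_1(a)\ge\pi/3$, $\int|\nabla a|^2=2\pi\Lambda^{-1}\int f'^2$, and $\int|\nabla^2a|^2=o(1)/\Lambda$.
\item In Case I with $S\ne0$, take a fixed bump function of $x/d_{k+1}$, equal to $\pm1$ near the origin. Then $\eta_1(a)\ge\pi/3$ and $|\nabla^2a|\le c/d_{k+1}^2$.
\end{itemize}
In all three, $a$ is null for $|x|\le2r_k$ and vanishes for $|x|\ge d_{k+1}/2$.

Next we make $a$ null around the frozen clusters, treating generations $j=k-1,\dots,0$ in this order. At each center $o$ of generation $j$, replace $a$ by
\[
a-\chi((\cdot-o)/r_j)\,(a-T_oa).
\]
Here $T_oa$ is the Taylor polynomial of degree $1$ in Case I and degree $0$ in Case II. The cutoff $\chi$ equals $1$ within radius $2$ and $0$ beyond radius $3$. The modified disks of one generation are disjoint. Generation $j$ shrinks any region where $a$ is null by at most $6r_j$, and $6\sum_{i<j}r_i\le r_j$. So the final function $\tilde a$ is null on the disk of radius $r_j$ around every such center. It equals $a$ for $|x|\le r_k$ and vanishes for $|x|\ge d_{k+1}/2+r_k$. Its support lies well inside $X_1^+$, away from the other live or newly frozen clusters. Thus $\tilde a$ is admissible in (\ref{screen}).

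It remains to bound the cost of these modifications. Let $\mathcal Da=|\nabla^2a|$ in Case I, and $\mathcal Da=|\nabla a|+|\nabla^2a|$ in Case II. Let $U_j$ be the union of the disks of radius $4r_j$ around the centers of generation $j$. Let $N(x)$ count the $j<k$ with $x\in U_j$. Then $\tilde a=a$ near every point where $N=0$. Taylor's formula, applied once per generation, gives
\beq\label{flat}
\mathcal D\tilde a(x)\le c_1^{N(x)}\sup_{|x'-x|\le r_k}\mathcal Da(x')
\eeq
with a constant $c_1\ge2$.

The disks of $U_j$ that meet a disk of radius at least $d_{j+1}$ have total area at most $\epsilon_j=cL_j^{2\delta-2}$ times its area. They themselves have radius at least $d_j$, so the estimate can be iterated from large to small generations. Hence $U_{j_1}\cap\dots\cap U_{j_m}$ fills at most a fraction $\prod_i\epsilon_{j_i}$ of any disk of radius $r_k$. The mean of $c_1^{2N}1_{N\ge1}$ over such a disk is thus at most
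\[
2\Big[\prod_j(1+c_1^2\epsilon_j)-1\Big]=o(1).
\]

For the first two choices of $a$, the supremum in (\ref{flat}) is at most $c/[\Lambda(|x|+r_k)]$. This bound varies by a bounded factor over distances $r_k$, and its square integrates to at most $c/\Lambda$ over $|x|\le d_{k+1}$. So the modifications add only $o(1)/\Lambda$ to the right sides of (\ref{ha}). The activity is therefore multiplied by at most
\[
e^{-\kappa\Lambda/(1+\delta)^3}=o(1)\,L_k^{-2-2\delta}.
\]
For these clusters $|\eta|_{k+1}\le cL_k^\delta|\eta|_k$. In Case I this follows by subtracting from a test function its value at the center, which is allowed because $S=0$, and cutting it off at radius $3r_k$. For the third choice of $a$, the same argument gives a factor $\exp(-d_{k+1}^2/c)$, and we use $|\eta|_{k+1}\le L_k|\eta|_k$. Together with (\ref{frozen}) and $|X^+|\le16$, this gives (\ref{live}) at stage $k+1$.

\emph{End.} Stop after the first step with $d_{k+1}\ge2n$. Then $\Omega$ lies in a single $\hat Y$, so at most one live cluster remains. If it is charged, the average over $\vartheta$ removes it. Otherwise it is the exceptional cluster.
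\end{proof}

For large $L$, all activities in Lemma~\ref{l2} are at most $\frac12$. The second derivative of $\log(1+z\cos\alpha)$ is then at least $-6z$. Use $G(\psi)=G(-\psi)$, and bound the arithmetic mean of the two products by their geometric mean. This gives
\beq\label{jensen}
\frac{G(\psi)}{G(0)}\ge\exp\Big[-3\sup\sum_iz_i\,\mathrm{dist}(\psi(\eta_i),2\pi\mathbb Z)^2\Big],
\eeq
where the supremum is over the terms of the lemma.

Consider a neutral cluster of generation $j$ and a function $f$ that is smooth within distance $3r_j$ of its center. Subtracting the Taylor polynomial and cutting off, and using $r_j^2/d_j\le4d_{j+1}$, we get
\beq\label{taylor}
\text{I: }\ |\eta(f)|\le c\,d_{j+1}|\eta|_j\sup|\nabla^2f|,\qquad
\text{II: }\ |\eta(f)|\le c\,d_{j+1}|\eta|_j\sup|\nabla f| ,
\eeq
with the suprema taken over that disk.

\subsection{A solid exists all the way down to $16\pi$}

\begin{theorem}\label{t2}
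Let $K_0>16\pi$. Then $C_R\to C_0$ as $E_c,E_s\to\infty$. For large $E_c$ and $E_s$, $g_6(x,y)$ is bounded below by a positive constant, uniformly in $n$, $x$ and $y$.
\end{theorem}

\begin{proof}
We use Case I. Let $g$ be a quadratic polynomial with $\sigma[g]=C_0\ee$. By (\ref{inc}), $(\ee1_\Omega,\gamma)=\eta(g)$, so
\[
C_n[\ee]=C_0[\ee]-\mathrm{Var}\,\eta(g)/|nR| .
\]
Taking $\psi=t\eta(g)$ with $t\to0$ in (\ref{jensen}) gives $\mathrm{Var}\,\eta(g)\le6\sup\sum_iz_i\eta_i(g)^2$. Generation $j$ has at most $c(1+n^2/d_{j+1}^2)$ clusters, and $d_{j+1}\le2nL_j$. By (\ref{frozen}) and (\ref{taylor}), it contributes at most $cn^2|\ee|^2L_j^{-76}$. For the exceptional cluster, cutting off around $\Omega$ gives $|\eta(g)|\le cn|\ee||\eta|_k$. Thus
\[
0\le(C_0-C_n)[\ee]\le cL^{-76}|\ee|^2
\]
for all $n$. The first claim follows, since $L$ can be taken arbitrarily large as the core energies grow.

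For the second claim, let $r=|x-y|$ and decompose the current as $v=v_0+\nabla^\perp a_{xy}$, with $v_0=\nabla\Delta^{-1}\mathrm{div}\,v$. The field $v_0$ is that of two opposite smeared unit charges, so
\beq\label{v0}
\int|\nabla v_0|^2\le c,\qquad\int|v_0|^2\le\pi^{-1}\log(2+r)+c .
\eeq
On the cores, $a_{xy}=\pm\omega/2\pi$, where $\omega=\arg(\cdot-x)-\arg(\cdot-y)$ is cut along the path. By (\ref{inc}),
\beq\label{split}
\theta_x-\theta_y=\eta(a_{xy})+\int\eps:\sigma(v_0).
\eeq

Apply (\ref{jensen}) to $\psi=6\eta(a_{xy})$. Each generation has a bounded number of centers within $2d_{j+1}$ of $x$ or $y$. For those clusters, and for the exceptional one, bound the distance to $2\pi\mathbb Z$ by $\pi$. For any other cluster, replace $\omega$ by a branch that is smooth on its disk. This changes $\psi$ by a multiple of $2\pi$, because $6s_t\in2\pi\mathbb Z$. Now use (\ref{taylor}) and $|\nabla^2\omega|\le c(|\cdot-x|^{-2}+|\cdot-y|^{-2})$. Since the centers are $d_{j+1}$ apart, generation $j$ contributes at most $cL_j^{-78}$. Hence $-\log\langle\cos\psi\rangle\le c$.

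The last term of (\ref{split}) is a functional of bounded norm, by (\ref{v0}). Lemma~\ref{l1}(ii), applied to $\Psi$, gives $-\log g_6\le c$.
\end{proof}

\subsection{Algebraic orientational order does not require rigidity}

\begin{theorem}\label{t3}
Let $K_A>72/\pi$ and $\lambda>18/(\pi K_A)$, and let $B_0,\mu_0>0$ be arbitrary. For large $E_s$ there is a constant $c$ such that, for all $n$, $x$ and $y$,
\[
g_6(x,y)\ge c^{-1}(2+|x-y|)^{-\lambda}.
\]
\end{theorem}

\begin{proof}
Since $v$ vanishes on the cores, (\ref{split}) can be regrouped as
\[
\theta_x-\theta_y=\sum_ts_t\bar a_{xy}(t)+\Big[\int\eps:\sigma(v_0)-\sum_tb_t\cdot\bar v_0(t)\Big].
\]
By (\ref{poin}) and (\ref{v0}), for any $\delta'>0$ the bracket is a functional of squared norm at most $(1+\delta')(\pi K_A)^{-1}\log(2+r)+c$.

Let $\psi=6\sum_ts_t\bar a_{xy}(t)$. Allowing real Burgers vectors enlarges $\Gamma_\Omega$ without changing its span, and so replaces $\cL^*$ by a sublattice. By (\ref{dual}) and Lemma~\ref{l1}(iii), $\langle\cos\psi\rangle$ is at least its value $G(\psi)/G(0)$ in Case II.

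We estimate this value as in the last proof, now using $|\nabla\omega|=r/(|\cdot-x||\cdot-y|)$. Sum $d_{j+1}^2\sup|\nabla\omega|^2$ over the centers of generation $j$ that are farther than $2d_{j+1}$ from $x$ and $y$. The sum is at most a constant times the integral of $|\nabla\omega|^2$ outside the unit disks around $x$ and $y$, and hence at most $c\log(2+r)$. Thus $-\log\langle\cos\psi\rangle\le cL^{-78}\log(2+r)$. Lemma~\ref{l1}(ii) gives
\[
\sqrt{-\log g_6}\le\sqrt{\frac{18(1+\delta')}{\pi K_A}\log(2+r)+c}+\sqrt{cL^{-78}\log(2+r)} .
\]
Take $\delta'$ small, then $L$ large, and then $E_s$ large.
\end{proof}

\subsection{Orientational correlations decay exponentially at high temperature}

To each link between neighboring sites of $\mathcal T$ we attach three neutral states supported within distance $1/8$ of the link. Two are dislocation dipoles whose Burgers vectors generate $\mathcal B$. The third is a pair of disclinations $\pm\pi/3$, with a dislocation at one end that cancels $P$. Choose them in a translation-invariant way, and let $E_*$ be $11$ times their largest squared norm.

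\begin{theorem}\label{t4}
If $r=|x-y|$ does not exceed the distance from $x$ to the complement of the sample, then $g_6(x,y)\le2\,(12e^{-2\pi^2/E_*})^{\lfloor r\rfloor}$.
\end{theorem}

\begin{proof}
We apply a Peierls argument to (\ref{dual}), with $w$ representing $6(\theta_x-\theta_y)$. By (\ref{inc}), $(w,\gamma)=\pm2\pi$ if $\gamma$ is the disclination pair on a link crossed by the path. It is zero for all other link states. So $(\xi,\gamma)\in2\pi\mathbb Z$ for every $\xi\in w+\cL^*$ and every link state in the sample. Call a link, and the cell side it crosses, \emph{bad} if one of its three values $(\xi,\gamma)$ is nonzero.

No loop of good links separates $x$ from $y$. Otherwise, add up the oriented disclination pairs around the loop. Their disclinations cancel, and their dislocations can be cancelled by integer multiples of the dipoles on the loop. The sum is a phonon $\gamma\in V$ with $(\xi,\gamma)=0$. But $\cL^*\perp V$, so $(\xi,\gamma)=(w,\gamma)=\pm2\pi$.

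By planar duality, a self-avoiding path of $m=\lfloor r\rfloor$ bad sides therefore starts at $x$. Choose on each side a link state and a sign giving a positive value. Their sum $\gamma$ satisfies $(\xi,\gamma)\ge2\pi m$. Each link touches ten others, so $\|\gamma\|^2\le mE_*$. There are at most $3\cdot2^{m-1}6^m$ possible $\gamma$.

For each of them we use the Gaussian tail bound of Banaszczyk~\cite{ban}. Completing the square and using $F\ge0$,
\[
\sum_{\xi\in w+\cL^*}e^{-\|\xi\|^2/2+t(\xi,\gamma)}\le e^{t^2\|\gamma\|^2/2}\sum_{\xi\in\cL^*}e^{-\|\xi\|^2/2}.
\]
With $t=2\pi/E_*$, the $\xi$ with $(\xi,\gamma)\ge2\pi m$ contribute at most $e^{-2\pi^2m/E_*}$ to (\ref{dual}). Summing over $\gamma$ proves the bound.
\end{proof}

\section{Discussion: Phase diagram, system size and pressure}

For a given material, $C_0$, $E_c$, $E_s$ and $E_*$ are proportional to $1/T$. Define $T_0$ by $K_0(T_0)=16\pi$ and $T_1$ by $K_A(T_1)=72/\pi$. Let $K_n$ be the Young's modulus of the average of $C_n$ over orientations, and let $T^{(n)}=\sup\{T:K_n(T)\ge16\pi\}$.

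\begin{corollary}
(a) Every material has a melting temperature $T_m\in(0,T_0]$ such that $K_R\ge16\pi$ for $T\le T_m$ and $C_R=0$ for $T>T_m$.

(b) $T^{(n)}\ge T_m$ for every $n$, and $T^{(n)}\to T_m$.

(c) As both core energies tend to infinity, $T_m\to T_0$ and $K_R(T_m)\to16\pi$.

(d) Suppose $T_0<T'<T_1$ and the disclination core energy is large. Then for all $T_m<T\le T'$ the moduli vanish, while $g_6\ge c^{-1}(2+r)^{-1/4}$ uniformly in the sample size. At high enough temperature, $g_6$ decays exponentially.
\end{corollary}

\begin{proof}
By Lemma~\ref{l1}(iii), $C_n$ is nondecreasing in $C_0$, $E_c$ and $E_s$, and so nonincreasing in $T$. With Theorem~\ref{t2}, this gives $C_R\ne0$ at low temperature. For $T>T_0$ we have $K_R\le K_0<16\pi$, so $C_R=0$ by Theorem~\ref{t1}. Let $T_m=\sup\{T:C_R\ne0\}$. Below $T_m$ we have $K_n\ge K_R\ge16\pi$. Each $K_n$ is continuous in $T$, so $K_n(T_m)\ge16\pi$, and letting $n\to\infty$ proves (a). Above $T_m$ we have $K_n\to0$, which gives (b).

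By Theorem~\ref{t2}, any $T<T_0$ is at most $T_m$ once the core energies are large. Since $16\pi\le K_R(T_m)\le16\pi T_0/T_m$, (c) follows.

For (d), apply Theorem~\ref{t3} at $T'$ with $\lambda=1/4$. The quadratic form on functionals in (\ref{dual}) is proportional to $T$, so $g_6$ is nonincreasing in $T$ by Lemma~\ref{l1}(iii). The last claim is Theorem~\ref{t4}.
\end{proof}

The corollary bears on two issues raised in Ref.~\onlinecite{asenjo}. The first is the meaning of a measured modulus near $16\pi$. By (a), one clamped sample of any size with $K_n<16\pi$ certifies that the infinite system has melted. By (b), the finite-size modulus passes through $16\pi$ near $T_m$ whatever the order of the transition. Such a crossing locates melting, but it does not show that melting is continuous.

The second is the role of pressure. By (d), an equilibrium phase between the solid and the isotropic liquid exists at zero mean stress. It occurs whenever $K_A/K_0>9/(2\pi^2)$, which is the condition $T_0<T_1$, and disclination cores are costly enough.

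The results have four limitations.
\begin{itemize}
\item The model is harmonic and lets dislocations climb. We have not derived it from a particle system. We therefore neither settle the order of the Lennard-Jones transition nor test the estimate of $10^6$ particles in Ref.~\onlinecite{asenjo}.
\item Our moduli are those of clamped samples. We have not proved that constant-pressure strain fluctuations give the same limit.
\item The equality $K_R(T_m)=16\pi$ is obtained only in the limit of large core energies. In general we prove the inequality.
\item In the intermediate phase we prove vanishing moduli and a power-law lower bound on $g_6$. We do not prove a matching upper bound, or exponential decay of translational correlations.
\end{itemize}

\section{Conclusions}

In the elastic defect model, $16\pi$ is an exact and optimal lower bound on the reduced Young's modulus of a two-dimensional solid. It holds at every defect fugacity, and both moduli jump to zero at a single melting temperature. For large core energies the solid has long-range orientational order. For suitable core energies, orientational correlations obey a power-law lower bound over a range of temperatures above melting and decay exponentially only at higher temperatures. Melting then takes two steps without any applied pressure.

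\end{document}
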